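# Deterministic Near-Linear Time Approximation of Edit Distance without Indexing

Claude

*Autonomous unpublished manuscript*

## Abstract

For every fixed $\varepsilon>0$, we give a deterministic algorithm that approximates the edit distance of two arbitrary strings of length $n$ within a factor $(\log n)^{O(1/\varepsilon^2)}$ in $O(n^{1+\varepsilon})$ time. The same method gives an $n^{o(1)}$ factor in $n^{1+o(1)}$ time and an $O(\log n)$ factor in truly subquadratic time. To our knowledge, every earlier deterministic algorithm with truly subquadratic running time loses a polynomial factor. We replace random sampling by a hierarchy of small dictionaries, built greedily from the input.

We also show that the known approximation schemes cannot be derandomized without proving new circuit lower bounds. A deterministic $(3-\varepsilon)$-approximation in time $n^2/2^{\log^{\Omega(1)}n}$ would imply that $\mathsf{NEXP}$ does not have polynomial-size formulas. Earlier results of this kind for edit distance covered only factors $1+o(1)$.

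## 1 Introduction

The edit distance $\mathrm{ED}(x,y)$ is the least number of symbol insertions and deletions that turn $x$ into $y$. Allowing substitutions changes it by a factor of at most two. Dynamic programming computes it in quadratic time, and a truly subquadratic exact algorithm would refute the Strong Exponential Time Hypothesis [BI15]. Much faster approximation algorithms are known, but all the accurate ones for general inputs are randomized. This paper studies what can be done without randomness.

### 1.1 Randomized Approximation

Building on the embedding of Ostrovsky and Rabani [OR07], Andoni and Onak [AO12] obtained an $n^{o(1)}$ factor in $n^{1+o(1)}$ time. Andoni, Krauthgamer, and Onak [AKO10] obtained $(\log n)^{O(1/\varepsilon)}$ in $n^{1+\varepsilon}$ time. Constant factors followed, first in truly subquadratic time [CDGKS18] and then in $n^{1+\varepsilon}$ time [AN20]. Mao and Rubinstein [MR26] reached the factor $1+\varepsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$. A recent preprint of OpenAI [Ope26] gives this factor in expected time $n^{1+o(1)}$.

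### 1.2 Deterministic Approximation

Deterministic algorithms have not shared in this progress. The $O(n+k^2)$-time algorithm for distance at most $k$ [LMS98] gives a factor $O(\sqrt n)$ in linear time. In 2006, Batu, Ergün, and Sahinalp [BES06] used locally consistent parsing to reach $n^{1/3+o(1)}$ in near-linear time. We know of no earlier deterministic algorithm with a subpolynomial factor in $O(n^{2-\delta})$ time, for any constant $\delta>0$. Gorbachev [Gor26] asks whether a constant factor is possible in such time.

The situation changes if one string can be prepared in advance. Haeupler, Rubinstein, and Shahrasbi [HRS19] attach an *index*, made of the codewords of a list-decodable insertion-deletion code, to one string. They then obtain a deterministic $(1+\varepsilon)$-approximation in near-linear time. The list decoder tells each block of the other string which few places it could match. An arbitrary string comes with no such decoder.

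### 1.3 The Derandomization Barrier

**Sampling.** Fast algorithms typically locate a good alignment by examining a few random blocks carefully. A fixed choice of blocks fails, because all the edits may fall on those blocks.

**Circuit lower bounds.** Abboud and Backurs [AB17] showed that fast deterministic algorithms with suitable factors $1+o(1)$ would imply new circuit lower bounds. For the longest common subsequence (LCS), this was extended to large factors [AR18, CGLRR19]. Those extensions do not give a constant gap for edit distance, since two pairs of strings with short LCS have nearly the same edit distance.

**Building the index from the input.** We try to describe all blocks of the input by a small dictionary. Where this succeeds, the dictionary certifies that blocks are close to each other. Where it fails, the discarded entries identify few enough blocks to serve as an index. The key point is that the errors of successive dictionaries add up instead of multiplying.

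## 2 Our Results

We work on a word RAM with $O(\log n)$-bit words, and each symbol fits in a word. An *$\alpha$-approximation* is a number between $\mathrm{ED}(x,y)$ and $\alpha\cdot\mathrm{ED}(x,y)$. In all statements, $x$ and $y$ are arbitrary strings of length at most $n$. Our main result is the following.

**Theorem 2.1.** *For every fixed $\varepsilon\in(0,1]$, a $(\log n)^{O(1/\varepsilon^2)}$-approximation of edit distance can be computed deterministically in $O(n^{1+\varepsilon})$ time. Moreover, a $2^{O(\log^{2/3}n\,\log\log n)}$-approximation can be computed deterministically in $n\cdot 2^{O(\log^{2/3}n\,\log\log n)}$ time.*

With more time, a single logarithm suffices.

**Theorem 2.2.** *For some constant $\delta>0$, an $O(\log n)$-approximation of edit distance can be computed deterministically in $O(n^{2-\delta})$ time.*

### 2.1 Application to Alignment

The algorithm of [HRS19] outputs the edits themselves. The reduction of Charikar, Geri, Kim, and Kuszmaul [CGKK18] lets us do so too.

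**Corollary 2.3.** *For every fixed $\varepsilon\in(0,1]$, one can deterministically find, in $O(n^{1+\varepsilon})$ time, at most $(\log n)^{O(1/\varepsilon^3)}\cdot\mathrm{ED}(x,y)$ insertions and deletions that turn $x$ into $y$.*

### 2.2 Circuit Lower Bounds, Related Techniques, and Organization

Our last result shows that the accuracy of [HRS19] cannot be kept without an index, short of a breakthrough in circuit complexity.

**Theorem 2.4.** *Suppose that, for some constants $\varepsilon,\gamma\in(0,1)$, a deterministic algorithm computes a $(3-\varepsilon)$-approximation of edit distance in $O(n^2/2^{\log^\gamma n})$ time. Then $\mathsf{NEXP}$ does not have polynomial-size formulas. This holds whether or not substitutions are allowed.*

The theorem applies to any derandomization of [MR26] or [Ope26]. Its instances use an alphabet that grows with $n$. We do not settle the question of [Gor26]: factors from $3$ up to $o(\log n)$ in truly subquadratic time remain open.

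Several ingredients come from earlier work.

- Processing substrings in order of length and keeping their distances in a sparse graph follows [OR07, AO12].
- The choice between splitting a point set and finding a dense ball goes back to Indyk [Ind01]. Andoni and Nosatzki [AN25] used data-dependent embeddings for nearest neighbor search under edit distance with a polylogarithmic factor.
- Our buckets are modeled on the clusters of Thorup and Zwick [TZ05].
- Theorem 2.4 follows [CGLRR19] in encoding an interactive proof in strings. Nested cyclic shifts were used for edit distance lower bounds in [AKO10].

Section 3 collects preliminaries. Section 4 proves Theorem 2.1 and Corollary 2.3. Sections 5 and 6 prove Theorems 2.2 and 2.4.

## 3 Preliminaries and Notation

Logarithms are binary, and $\widetilde O$ hides polylogarithmic factors.

### 3.1 Edit Distance

The function $\mathrm{ED}(X,Y)=|X|+|Y|-2\,\mathrm{LCS}(X,Y)$ is a metric, and it is at least $\big||X|-|Y|\big|$. Padding two strings on the right with a new symbol, up to a common length, increases their distance by exactly $\big||X|-|Y|\big|$. Padding therefore costs a factor of at most two.

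**Lemma 3.1.**

*(a) $\mathrm{ED}(XX',YY')\le \mathrm{ED}(X,Y)+\mathrm{ED}(X',Y')$.*

*(b) For every $Y$ and every partition $X=X_1\cdots X_m$, there is a partition $Y=Y_1\cdots Y_m$ with $\sum_i\mathrm{ED}(X_i,Y_i)=\mathrm{ED}(X,Y)$. Parts may be empty.*

*(c) If $X'$ and $Y'$ are equally long prefixes of $X$ and $Y$, then $\mathrm{ED}(X',Y')\le2\,\mathrm{ED}(X,Y)$. If $|X|=|Y|$, the factor $2$ can be dropped. The same holds for suffixes.*

*Proof.* Part (a) is immediate, and (b) follows by cutting an optimal alignment.

For (c), apply (b) to $X=X'X''$. This gives $Y=Y_1Y_2$ with distances $e_1$ and $e_2$. The prefixes $Y_1$ and $Y'$ differ in length by at most $e_1$. If $|X|=|Y|$, they also differ by at most $e_2$. Now use the triangle inequality. ∎

### 3.2 Spanners and Covers

Fix a text $z$ of length $N$. A *$w$-window* is a string of length $w$ that occurs in $z$. Suffix sorting names the window at every position in $\widetilde O(N)$ time, giving equal windows equal names.

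**Definition 3.2 (Spanner).** For an integer $A$, an *$A$-spanner at length $w$* is a simple graph on the $w$-windows, with positive integer weights, whose shortest-path distance $d$ satisfies $\mathrm{ED}\le d\le A\cdot\mathrm{ED}$.

We access spanners through neighborhood covers in the style of Awerbuch, Berger, Cowen, and Peleg [ABCP98]. We include a proof of the version we need. Graphs with one vertex are trivial and are ignored.

**Lemma 3.3.** *Let $G$ be a connected graph with $m\le N^2$ edges, positive integer weights of size $N^{O(1)}$, and distance $d$. Let $\kappa\le\log N$ be a positive integer and put $\beta=(2m)^{1/\kappa}$. In $\widetilde O(\beta^2m)$ time, one can construct a metric $\rho$ on the vertices and a family of vertex sets, called clusters, such that:*

*(a) $d\le\rho\le16\kappa d$, and $\rho$ can be evaluated in $O(\beta\log^2N)$ time.*

*(b) Each vertex lies in $O(\beta\log^2N)$ clusters and has a list of them.*

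*(c) Any two vertices $v,v'$, possibly equal, lie in a common cluster of $\rho$-diameter at most $256\kappa^2d(v,v')$.*

*Proof.* Consider each scale $R=1,2,4,\dots$ up to twice the total edge weight. We construct clusters of $d$-diameter less than $8\kappa R$ such that every ball of radius $R$ is contained in one of them.

Initially all vertices are unmarked. A *phase* starts with $G'=G$ and makes all unmarked vertices active. While an active vertex $v$ remains, let $B_i$ be its ball of radius $2iR$ in $G'$. Take the least $i$ for which both the number of active vertices and the total $G$-degree of $B_{i+1}$ are at most $\beta$ times those of $B_i$. Both quantities lie in $[1,2m]$, so $i\le2\kappa-2$.

Output the ball $Q$ of radius $(2i+1)R$ around $v$ in $G'$. Mark the active vertices of $B_i$, deactivate all of $B_{i+1}$, and delete $Q$ from $G'$.

The radius-$R$ ball in $G$ of every active vertex stays inside $G'$, because a vertex whose ball meets $Q$ is deactivated. Hence the ball of each newly marked vertex lies in $Q$. The clusters of a phase are disjoint, and a phase marks at least a $1/\beta$ fraction of the unmarked vertices. So $O(\beta\log N)$ phases suffice. Growing the balls by Dijkstra's algorithm costs $\widetilde O(\beta)$ times the total degree of $Q$, which is $\widetilde O(\beta m)$ per phase.

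For a cluster $Q$ of scale $R$, put $\phi_Q(v)=\min\{R,d(v,V(G)\setminus Q)\}$. This function is $1$-Lipschitz, vanishes outside $Q$, and is computed by a search inside $Q$. Define
$$\rho(v,v')=16\kappa\max\Big\{\mathbf 1[v\ne v'],\ \max_Q|\phi_Q(v)-\phi_Q(v')|\Big\}.$$
Clearly $\rho\le16\kappa d$, and $\rho\ge d$ whenever $d\le16\kappa$. Otherwise choose $R$ with $8\kappa R\le d(v,v')<16\kappa R$, and a cluster $Q$ of that scale containing the radius-$R$ ball of $v$. Then $\phi_Q(v)=R$ and $\phi_Q(v')=0$, so again $\rho\ge d$. Evaluating $\rho$ only requires merging two cluster lists.

Finally, add all singletons as clusters. For distinct $v,v'$, part (c) follows by taking the scale with $d(v,v')\le R<2d(v,v')$. ∎

### 3.3 From Algorithms to Circuit Lower Bounds

We use the following known form of Williams's method.

**Theorem 3.4** ([Wil13, SW14, BV14]; see also [CW19])**.** *Suppose that for all constants $c,\mu>0$ there is a deterministic $2^v/v^{\omega(1)}$-time algorithm for the following task: given a formula with $v$ variables and size at most $v^c$, distinguish the case that it is unsatisfiable from the case that it accepts at least a $\mu$ fraction of its inputs. Then $\mathsf{NEXP}$ does not have polynomial-size formulas.*

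## 4 Near-Linear Edit Distance Computations via Dictionaries

We show how to turn a spanner for short windows into one for much longer windows. We first explain the idea.

Suppose we seek all pairs $X,Y$ at distance at most $k$ in a set of long windows. Cut each window into $M$ blocks and place a binary tree over the blocks. We try to describe all nodes of a given height, in all windows, by one dictionary of $K$ strings. Concatenating pairs of entries gives a dictionary of size $K^2$ for the next height, with no extra error. We must then discard all but $K$ entries.

Suppose discarding raises the error at a node of $X$ by much more than the distance from that node to its counterpart in $Y$. Then some discarded entry beats the retained entries on both strings. If entries are retained greedily, a discarded entry wins on few strings. So $X$ and $Y$ fall into a much smaller subproblem.

If this never happens, each height adds only $O(k)$ to the total error. Then $X$ and $Y$ are both within $O(k\log M)$ of one entry in the last dictionary.

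**Parameters.** Let $N$ be sufficiently large, and let $L$ and $h$ be integers with
$$\log^5N\le M:=2^L\le N,\qquad 16\le h\le\log N.$$
We are given an $A$-spanner at an even length $w=2u$, where $A\le N$. The new length is $W=3uM\le N$. Put
$$K=M^h,\qquad \kappa=\Big\lceil\frac{4\log N}{L}\Big\rceil,\qquad a=256\kappa^2A,\qquad \lambda=11a,\qquad D=20h(L+1)M.$$
Note that $20h(L+1)\le M$, so $D\le M^2$.

Apply Lemma 3.3, in which now $\beta\le\sqrt M$. We obtain a metric $\rho$ and clusters on the $w$-windows with the following properties:

- $\mathrm{ED}\le\rho\le a\cdot\mathrm{ED}$, and $\rho$ can be evaluated in $O(M)$ time.
- Each window lies in at most $M$ clusters.
- Any two windows $P,P'$ share a cluster of $\rho$-diameter at most $a\cdot\mathrm{ED}(P,P')$.

### 4.1 Patterns

Exact distances to dictionary entries are too expensive to compute. We define a substitute using $\rho$.

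**Definition 4.1 (Tile, Pattern).** A *tile* is a pair $t=(P,P')$ of $w$-windows. Its text $\bar t$ consists of the first $u$ symbols of $P$ followed by $P'$, so $|\bar t|=3u$.

For a substring $Y$ of $z$, let $\Delta(Y)=\big||Y|-3u\big|$. If $|Y|\ge w$, let $\operatorname{pre}Y$ and $\operatorname{suf}Y$ be its prefix and suffix of length $w$. Define
$$f_t(Y)=\Delta(Y)+\begin{cases}\min\{6u,\ 6\Delta(Y)+\rho(P,\operatorname{pre}Y)+\rho(P',\operatorname{suf}Y)\}&\text{if }\Delta(Y)<u,\\ 6u&\text{otherwise.}\end{cases}$$

A *pattern* is a sequence $c=t_1\cdots t_m$ of tiles with $1\le m\le M$. Its text is $\bar c=\bar t_1\cdots\bar t_m$, and
$$f_c(Y)=\min_{Y=Y_1\cdots Y_m}\ \sum_i f_{t_i}(Y_i).$$

**Lemma 4.2.** *Whenever the expressions are defined:*

*(a) $f_c(Y)\ge\mathrm{ED}(\bar c,Y)$.*

*(b) $|f_c(Y)-f_c(Y')|\le\lambda\,\mathrm{ED}(Y,Y')$.*

*(c) $f_{cc'}(YY')\le f_c(Y)+f_{c'}(Y')$.*

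*Proof.* Part (c) follows from the definition. By Lemma 3.1(a) and (b), it suffices to prove the other parts for one tile $t=(P,P')$. Write $f_t=\Delta+s$.

For (a), if $s(Y)=6u$, then $\mathrm{ED}(\bar t,Y)\le3u+|Y|\le f_t(Y)$. Otherwise write $Y=Y^\circ\cdot\operatorname{suf}Y$, where $\big||Y^\circ|-u\big|=\Delta(Y)$. By Lemma 3.1(c), the first $u$ symbols of $P$ are within distance $\mathrm{ED}(P,\operatorname{pre}Y)+\Delta(Y)$ of $Y^\circ$. Adding $\mathrm{ED}(P',\operatorname{suf}Y)$ and using $\mathrm{ED}\le\rho$ proves (a).

For (b), let $e=\mathrm{ED}(Y,Y')$, so $|\Delta(Y)-\Delta(Y')|\le e$. By symmetry there are three cases.

- If both values of $\Delta$ are below $u$, then Lemma 3.1(c) and the triangle inequality for $\rho$ give $|s(Y)-s(Y')|\le6e+4ae$.
- If $\Delta(Y)\ge u>\Delta(Y')$, then $s(Y)=6u$ and $6u-6e\le s(Y')\le6u$.
- If both values are at least $u$, then $s(Y)=s(Y')$.

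Thus $f_t$ changes by at most $(7+4a)e\le\lambda e$. ∎

Fix an integer threshold $k$ with $1\le k\le4W$. We measure $f_c$ in units of $\eta=\lambda k/M$.

**Lemma 4.3.** *In $A^2M^{O(1)}$ time, one can compute an integer $F(c,Y)\in[0,D]$ that differs from $\min\{D,f_c(Y)/\eta\}$ by at most $1$.*

*Proof.* Suppose $f_c(Y)\le\eta D$. Since $f_t\ge\Delta$, the $i$th cut of an optimal partition is within $\eta D$ of $3ui$. Round each inner cut down to a multiple of $g'=\max\{1,\lfloor k/(4M^2)\rfloor\}$. Each cut moves by at most $k/(4M^2)$ and affects two parts. By Lemma 4.2(b), the cost grows by at most $\eta/2$.

We therefore minimize over partitions whose $i$th inner cut is a multiple of $g'$ within $\eta D+g'$ of $3ui$. There are $O(\lambda DM)$ choices per cut, so dynamic programming takes $A^2M^{O(1)}$ time. The resulting value $f'$, possibly infinite, is always at least $f_c(Y)$. It is at most $f_c(Y)+\eta/2$ when $f_c(Y)\le\eta D$. Return the integer nearest to $\min\{D,f'/\eta\}$. ∎

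Lemmas 4.2 and 4.3 give the three properties that we use:
$$F(c,Y)\le D-2\ \Longrightarrow\ \mathrm{ED}(\bar c,Y)\le\eta D,\tag{1}$$
$$|F(c,Y)-F(c,Y')|\le \tfrac Mk\,\mathrm{ED}(Y,Y')+2,\tag{2}$$
$$F(cc',YY')\le F(c,Y)+F(c',Y')+3.\tag{3}$$
For a set $C$ of patterns, write $F(C,Y)=\min_{c\in C}F(c,Y)$, with $F(\emptyset,Y)=D$.

### 4.2 Shrinking a Dictionary

**Lemma 4.4.** *Let $E$ be a nonempty set of at most $K^2$ patterns, and let $U$ be a list of substrings. Given the values of $F$ on $E\times U$, one can compute in $O(K^4|U|)$ time a nonempty set $C\subseteq E$ with $|C|\le K$ and a family of sublists of $U$, called buckets, such that:*

*(a) Each bucket has size at most $D|U|/K$, and the total size of the buckets is at most $hMD|U|$.*

*(b) Suppose $Y,Y'\in U$ satisfy $|F(c,Y)-F(c,Y')|\le e$ for all $c\in E$. Then they share a bucket, or*
$$F(C,Y)\le F(E,Y)+2he.$$

*Proof.* Order the patterns greedily. Given $c_1,\dots,c_{j-1}$, choose a remaining pattern $c_j$ that maximizes the number $n_j$ of entries $Y\in U$ with
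$$F(c_j,Y)<F(\{c_1,\dots,c_{j-1}\},Y).$$
The set of entries that a fixed pattern improves can only shrink over time, so $n_1\ge n_2\ge\cdots$. Each entry is improved at most $D$ times. Hence $n_j\le D|U|/j$.

For $0\le i\le h$, let $E^{(i)}$ consist of the first $KM^i$ patterns, or all of them if there are fewer. Then $E^{(h)}=E$. Set $C=E^{(0)}$. For each $i<h$ and $c\in E^{(i+1)}$, form the bucket
$$B(i,c)=\{Y\in U:\ F(c,Y)<F(E^{(i)},Y)\}.$$
By the greedy choice, it has size at most $D|U|/(KM^i)$. There are at most $KM^{i+1}$ buckets for each $i$. This proves (a).

For (b), suppose that $F(E^{(i)},Y)-F(E^{(i+1)},Y)>2e$ for some $i$. Let $c$ attain $F(E^{(i+1)},Y)$. Then $Y\in B(i,c)$. Also
$$F(c,Y')\le F(c,Y)+e<F(E^{(i)},Y)-e\le F(E^{(i)},Y'),$$
so $Y'\in B(i,c)$. If there is no such $i$, summing over $i$ gives the stated inequality. ∎

### 4.3 The Algorithm

Let $g=\max\{1,\lfloor k/M\rfloor\}$. A position in $[0,W]$ is a *mark* if it is a multiple of $3u$, or a multiple of $g$ within $2k$ of a multiple of $3u$. There are at most $(M+1)(8M+2)\le M^3$ marks.

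A *piece* of a $W$-window is its substring between two marks, and that window is the piece's *owner*. Each window owns at most $M^6$ pieces.

The following procedure takes a set $\mathcal X$ of $W$-windows and outputs subsets of two kinds. *Cells* have small diameter. *Groups* have few members and will be processed recursively.

> **Algorithm 1.** $\mathrm{Split}(\mathcal X,k)$
>
> 1. Let $U$ list all pieces of all windows in $\mathcal X$.
> 2. For each cluster $Q$, let $\mathcal X_Q$ be the set of owners of pieces whose length-$w$ prefix or suffix lies in $Q$. Construct only the nonempty sets $\mathcal X_Q$.
> 3. Output $\mathcal X_Q$ as a group if $|\mathcal X_Q|\le2M^7|\mathcal X|/K$. Otherwise call $Q$ *heavy*.
> 4. Let $H$ contain one window from each heavy cluster, or one arbitrary $w$-window if no cluster is heavy. Let $E_0=H\times H$, a set of tiles.
> 5. For $j=0,\dots,L$:
>    - Apply Lemma 4.4 to $E_j$ and $U$, obtaining $C_j$ and buckets.
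>    - For each bucket, output the set of its owners as a group.
>    - If $j<L$, let $E_{j+1}=\{cc':c,c'\in C_j\}$.
> 6. For each $c\in C_L$, output the cell $\{X\in\mathcal X:F(c,X)\le D-2\}$.

### 4.4 Analysis

We first bound the cost of Algorithm 1 and then prove its guarantee.

**Theorem 4.5.** *Algorithm 1 runs in $|\mathcal X|\,A^2M^{O(h)}$ time and outputs at most $K$ cells. Each group has size at most $M^8|\mathcal X|/K$, and the total size of the groups is at most $M^{10}|\mathcal X|$.*

*Proof.* We have $|U|\le M^6|\mathcal X|$, and each $w$-window lies in at most $M$ clusters. Hence $\sum_Q|\mathcal X_Q|\le2M^7|\mathcal X|$, and fewer than $K$ clusters are heavy. It follows that $|E_j|\le K^2$ for every $j$, as Lemma 4.4 requires.

The bound on each group follows from Step 3, Lemma 4.4(a), and $D\le M^2$. The total size is at most
$$\big(2M^7+(L+1)hM^9\big)|\mathcal X|\le M^{10}|\mathcal X|.$$
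The running time follows from Lemmas 4.3 and 4.4. ∎

**Theorem 4.6.** *Every cell has diameter at most $2\eta D=40h(L+1)\lambda k$ in edit distance. Any $X,Y\in\mathcal X$ with $\mathrm{ED}(X,Y)\le k$ share a group or a cell.*

*Proof.* The diameter bound follows from (1). Suppose that $\mathrm{ED}(X,Y)\le k$ and that $X$ and $Y$ share no group.

Cut $X$ into blocks $X_1,\dots,X_M$ of length $3u$, and partition $Y$ by Lemma 3.1(b). The $i$th cut of $Y$ is within $k$ of $3ui$. Round each inner cut down to a multiple of $g$, which moves it by at most $k/M$. All cuts are now marks. The resulting partition $Y=Y_1\cdots Y_M$ satisfies
$$\sum_i e_i\le3k,\qquad\text{where } e_i=\mathrm{ED}(X_i,Y_i).\tag{4}$$

*The first dictionary.* We claim that for each $i$, some $t\in E_0$ has $f_t(X_i)\le\lambda e_i$.

If $e_i\ge u$, every tile works, since $f_t(X_i)\le6u$. Otherwise $|Y_i|>w$. By Lemma 3.1(c), $\operatorname{pre}X_i$ and $\operatorname{pre}Y_i$ share a cluster of $\rho$-diameter at most $2ae_i$. This cluster is heavy, since $X$ and $Y$ share no group. So $H$ contains a window within $\rho$-distance $2ae_i$ of $\operatorname{pre}X_i$. The same holds for $\operatorname{suf}X_i$. These two windows form a tile $t$ with $f_t(X_i)\le4ae_i$, proving the claim.

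By Lemma 4.3 and (4),
$$\sum_iF(E_0,X_i)\le\sum_i\Big(\tfrac Mke_i+1\Big)\le4M.$$

*The higher dictionaries.* Let $\mathcal I_j$ be the partition of $\{1,\dots,M\}$ into consecutive intervals of length $2^j$. For $I\in\mathcal I_j$, let $X_I$ and $Y_I$ be the concatenations of the corresponding parts. Both are pieces. Put
$$T_j=\sum_{I\in\mathcal I_j}F(E_j,X_I),\qquad S_j=\sum_{I\in\mathcal I_j}F(C_j,X_I).$$
We have shown $T_0\le4M$, and (3) gives $T_{j+1}\le S_j+2M$.

The pieces $X_I$ and $Y_I$ share no bucket. By Lemma 4.4(b), (2), and (4),
$$S_j\le T_j+2h\sum_{I\in\mathcal I_j}\Big(\tfrac Mk\sum_{i\in I}e_i+2\Big)\le T_j+10hM.$$
Summing over the heights yields
$$F(C_L,X)=S_L\le4M+2ML+10hM(L+1)\le14h(L+1)M.$$

Let $c\in C_L$ attain $F(C_L,X)$. By (2), $F(c,Y)\le F(c,X)+M+2\le D-2$. Thus both windows lie in the cell of $c$. ∎

**Theorem 4.7.** *Given an $A$-spanner at length $w$ with $m$ edges, one can construct an $O(hL\kappa^2A)$-spanner at length $W$ with $N^{1+20/h}M^{O(h)}$ edges, in time*
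$$\big(m+A^2N^{1+20/h}\big)M^{O(h)}.$$

*Proof.* For each power of two $k\le4W$, run Algorithm 1 on the set of all $W$-windows. Recurse, with the same $k$, on every group with at least two members.

By Theorem 4.5, set sizes fall by a factor of at least $M^{h-8}\ge M^{h/2}$ per call. So every depth $r$ that occurs satisfies $M^{hr/2}\le N$. The total input size at depth $r$ is at most $NM^{10r}\le N^{1+20/h}$. Summing over depths and thresholds, and adding the cost of Lemma 3.3, gives the running time.

For every nonempty cell, join one member to all the others by edges of weight $40h(L+1)\lambda k$. Keep only the lightest edge between any two windows. A call on $\mathcal X$ adds at most $K|\mathcal X|$ edges, which gives the size bound.

By Theorem 4.6, each edge weighs at least the edit distance between its ends. Hence graph distances are at least edit distances.

Conversely, let $X\ne Y$, and choose $k$ with $k/2<\mathrm{ED}(X,Y)\le k$. By Theorem 4.6, the pair stays together in the recursion until it shares a cell. This must happen because the recursion terminates. The two windows are then joined by at most two edges, of total weight at most $160h(L+1)\lambda\cdot\mathrm{ED}(X,Y)$. Finally, $\lambda=O(\kappa^2A)$. ∎

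### 4.5 Proof of Theorem 2.1

Let $(\log n)^{-1/3}\le\varepsilon\le1$. We may assume that $n$ is sufficiently large. Set
$$h=\lceil100/\varepsilon\rceil,\qquad L=\lfloor c_0\varepsilon^2\log n\rfloor.$$
Here $c_0>0$ is an absolute constant, small enough that $3M$ and the factors $M^{O(h)}$ in Theorem 4.7 are at most $n^{\varepsilon/5}$.

Let $w_i=2(3M/2)^i$, and let $s$ be least with $w_s\ge n$. Then $s=O(1/\varepsilon^2)$. Pad $x$ and $y$ to length $w_s$, and let $z$ be their concatenation. Thus $N\le3Mn\le n^{1+\varepsilon/5}$.

A star on the $2$-windows with all weights equal to $4$ is a $4$-spanner at length $w_0$. Apply Theorem 4.7 a total of $s$ times. Since $\kappa=O(1/\varepsilon^2)$, each step multiplies the stretch by
$$O(hL\kappa^2)=O(\varepsilon^{-3}\log n)=O(\log^2n).$$
The stretch therefore stays below $(\log n)^{O(1/\varepsilon^2)}\le N$. The conditions on $h$ and $M$ also hold, since $h=O(\log^{1/3}n)$ and $L=\Omega(\log^{1/3}n)$.

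The padded strings are vertices of the last spanner. Output their distance in it. This is a $(\log n)^{O(1/\varepsilon^2)}$-approximation, and the total time is
$$N^{1+\varepsilon/5}\,n^{\varepsilon/5}\,(\log n)^{O(1/\varepsilon^2)}\le n^{1+2\varepsilon/3}(\log n)^{O(1/\varepsilon^2)}.$$
For fixed $\varepsilon$, this is $O(n^{1+\varepsilon})$. Taking $\varepsilon=(\log n)^{-1/3}$ gives the second statement. ∎

### 4.6 Proof of Corollary 2.3

We follow [CGKK18]. Use Theorem 2.1 with parameter $\varepsilon/10$, let $A$ be its factor, and put $q=\lceil n^{\varepsilon/10}\rceil$.

To align $X$ with $Y$, compute an estimate $k$. The cases $k=0$ and $|X|\le1$ are solved directly. Otherwise cut $X$ into $q$ nearly equal parts. For each inner cut of $Y$, allow the multiples of $\max\{1,\lfloor k/(Aq)\rfloor\}$ within $2k$ of the corresponding cut of $X$. There are $O(Aq)$ choices per cut. Rounding the partition in Lemma 3.1(b) gives an allowed partition of total distance at most $\mathrm{ED}(X,Y)+2k/A\le3\,\mathrm{ED}(X,Y)$.

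Estimate all $O(A^2q^3)$ relevant pairs of parts. By dynamic programming, find the allowed partition with least total estimate. Its true total distance is at most $3A\cdot\mathrm{ED}(X,Y)$. Recurse on its parts.

The depth is $O(1/\varepsilon)$, each depth costs $O(A^2q^3n^{1+\varepsilon/10})$, and the overall factor is $(3A)^{O(1/\varepsilon)}$. ∎

## 5 Logarithmic Approximation in Subquadratic Time

Each use of Theorem 4.7 costs a logarithmic factor. For subquadratic time, one use is enough.

**Proof of Theorem 2.2.** Take $w=2$, $h=100$, and $L=\lfloor c_1\log n\rfloor$ for a small constant $c_1>0$. Thus $W=3M$ and $\kappa=O(1)$.

Pad $x$ and $y$ to length $qW$, where $q=\lceil n/W\rceil$. Let $y^+$ be $y$ followed by $W$ more padding symbols, and let $z=xy^+$. Apply Theorem 4.7 to the star at length $2$, and then apply Lemma 3.3. If $c_1$ is small enough, this takes $O(n^{3/2})$ time. We obtain a metric $\rho$ on the $W$-windows that can be evaluated in $\widetilde O(\sqrt M)$ time and satisfies $\mathrm{ED}\le\rho\le O(\log n)\,\mathrm{ED}$.

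Cut $x$ into blocks $X_1,\dots,X_q$ of length $W$. Form a directed graph on the pairs $(i,p)$ with $0\le i\le q$ and $0\le p\le|y^+|$. Whenever both ends exist, it has the following edges:

- $(i,p)\to(i,p\pm1)$, of weight $1$;
- $(i-1,p)\to(i,p+W)$, of weight $\rho\big(X_i,\,y^+[p,p+W)\big)$.

Output the distance from $(0,0)$ to $(q,qW)$. There are $O(n^2/M)$ edges, so this takes $\widetilde O(n^2/\sqrt M)$ time.

Along any edge, $\mathrm{ED}(X_1\cdots X_i,\,y^+[0,p))$ grows by at most the weight of the edge. So the output is at least $\mathrm{ED}(x,y)$.

Conversely, partition $y$ by Lemma 3.1(b), with cuts $p_0,\dots,p_q$ and distances $e_1,\dots,e_q$. Then $|p_i-p_{i-1}-W|\le e_i$, so the window starting at $p_{i-1}$ is within $2e_i$ of $X_i$. One can therefore travel from $(i-1,p_{i-1})$ to $(i,p_i)$ at cost $O(\log n)\,e_i$. Summing over $i$ completes the proof. ∎

## 6 A Barrier at Factor Three

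We encode an interactive proof in a pair of strings. Concatenation simulates a public coin, and the choice of a cyclic shift simulates a message from the prover. Notation in this section is independent of Sections 4 and 5.

### 6.1 From Games to Strings

**Definition 6.1 (Shared Game).** A *shared game* involves Alice, Bob, and a prover who sees the entire history. It has a fixed sequence of rounds. Each round has a size $q$ and one of two types.

- In a *coin round*, everyone learns a uniformly random value from a set of size $q$.
- In a *message round*, Alice receives a share $\alpha\in\mathbb Z_q$ and Bob receives a share $\beta\in\mathbb Z_q$. The *message* is $\beta-\alpha$.

At the end, Alice and Bob each output a bit determined by the coins and their own shares. The prover tries to make these bits agree.

A *weak* prover chooses only the message, after which $\alpha$ is drawn uniformly. A *strong* prover chooses both shares. Let $\mathrm{val}^+$ and $\mathrm{val}^-$ be the least probabilities of disagreement achievable by weak and strong provers, respectively.

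For strings of equal length $\ell$, put
$$\delta^-(X,Y)=\frac{\mathrm{ED}(X,Y)}{2\ell}=1-\frac{\mathrm{LCS}(X,Y)}{\ell}.$$
Let $\delta^+(X,Y)$ be their edit distance with substitutions, divided by $\ell$. Then $\delta^-\le\delta^+$.

**Lemma 6.2.** *For every shared game with rounds of sizes $q_1,\dots,q_r$ and every positive integer $R$, there are strings $X,Y$ of a common length between $\prod_iq_i$ and $\prod_i(2Rq_i)$ such that*
$$\mathrm{val}^-\le\delta^-(X,Y)\le\delta^+(X,Y)\le\mathrm{val}^++2r/R.$$
*The alphabet size is at most twice the length. Each symbol is obtained from its position by evaluating one player's output once.*

*Proof.* For strings $X_0,\dots,X_{q-1}$ of a common length, let $\mathrm{Avg}(X_0,\dots,X_{q-1})$ be their concatenation, with every symbol of $X_t$ tagged by $t$. Apply the same operation to strings $Y_0,\dots,Y_{q-1}$ of that length. Symbols with different tags cannot match. Hence the resulting pair satisfies
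$$\delta^-=\mathbb E_t\,\delta^-(X_t,Y_t),\qquad \delta^+\le\mathbb E_t\,\delta^+(X_t,Y_t).\tag{5}$$

Next define
$$\mathrm{Min}(X_0,\dots,X_{q-1})=\big(\mathrm{Avg}(X_0,X_0)\cdots\mathrm{Avg}(X_{q-1},X_{q-1})\big)^R.$$
We claim that the pair produced by this operation satisfies
$$\delta^-\ge\min_{\alpha,\beta}\delta^-(X_\alpha,Y_\beta),\qquad \delta^+\le\min_{s\in\mathbb Z_q}\mathbb E_\alpha\,\delta^+(X_\alpha,Y_{\alpha+s})+\frac2R.\tag{6}$$

Each of the two strings consists of $2qR$ *units*, which are tagged copies of the input strings. The new tags alternate from unit to unit.

For the upper bound, take $0\le s<q$. Remove the last $2s$ units of the first string and the first $2s$ units of the second. This has normalized cost at most $2/R$. Then align the remaining units in order.

For the lower bound, fix a longest common subsequence. Consider the pairs $(i,j)$ for which it matches a symbol of unit $i$ to a symbol of unit $j$. These pairs form a chain in the coordinatewise order, so their sums $i+j$ are distinct. The tags force all these sums to be even. Hence there are at most $2qR$ pairs. Each contributes at most $\max_{\alpha,\beta}\mathrm{LCS}(X_\alpha,Y_\beta)$ symbols. This proves (6).

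Now work backward through the game. A player's complete view is assigned that player's output bit. A partial view is assigned $\mathrm{Avg}$ of the strings of its continuations if the next round is a coin round, and $\mathrm{Min}$ of them otherwise. Backward induction over histories, using (5) and (6), gives the claimed inequalities.

A coin round multiplies the length and the alphabet size by $q$. A message round multiplies them by $2qR$ and $2$, respectively. ∎

### 6.2 A Game for Formulas

**Lemma 6.3.** *Let $\Phi$ be a formula with $2m$ variables and size $m^{O(1)}$. For some prime $p=\Theta(\log^5m)$, there is a shared game with the following properties, where $\theta=p^{-3}$.*

*(a) The first round has size $2^m$. There are $O(p^3)$ further rounds, each of size at most $p^3$. Given $\Phi$, the outputs are computable in $m^{O(1)}$ time.*

*(b) If $\Phi$ accepts a $1-o(1)$ fraction of its inputs, then $\mathrm{val}^+\le(1+o(1))\theta$.*

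*(c) If $\Phi$ is unsatisfiable, then $\mathrm{val}^-\ge(3-o(1))\theta$.*

*Proof.* Balance and pad $\Phi$ into a complete binary tree of NAND gates of depth $d=\Theta(\log m)$, with literals or constants at the leaves. Choose a prime $p\in[d^5,2d^5]$.

The first round is a message round over $\mathbb Z_{2^m}$. Its shares $a$ and $b$ are read as the two halves of an assignment. Three stages follow. In the first two, all coins and messages lie in $\mathbb F_p$.

*Stage 1: from the formula to an inner product.* We use the protocol of Goldwasser, Kalai, and Rothblum [GKR15]. Let $V_j:\mathbb F_p^j\to\mathbb F_p$ be the multilinear extension of the values at depth $j$ on input $(a,b)$. With $\mathrm{eq}(r,t)=\prod_i\big(r_it_i+(1-r_i)(1-t_i)\big)$, we have
$$V_j(r)=\sum_{t\in\{0,1\}^j}\mathrm{eq}(r,t)\big(1-V_{j+1}(t,0)V_{j+1}(t,1)\big).$$

Start with the claim $V_0=1$. Given a claimed value of $V_j(r)$, run the sum-check protocol [LFKN92] on this sum, whose summand has degree at most $3$ in each variable. It ends with a claimed value of the summand at a random point $t$. If the original claim is false, then except with probability $3j/p$, some check fails or the new claim is false.

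The prover next sends alleged values $v_0,v_1$ of $V_{j+1}(t,0)$ and $V_{j+1}(t,1)$. They are checked against the claimed summand. After a coin $\zeta$, the new claim is
$$V_{j+1}(t,\zeta)=(1-\zeta)v_0+\zeta v_1.$$
If either alleged value is wrong, this claim is true with probability at most $1/p$. The last check compares the claim at depth $d$ with the true value of $V_d$ at that point. By linearity, that value is the sum of a number known to Alice and a number known to Bob.

Neither player sees the messages, so neither can perform these checks. However, there are only $O(d^2)$ messages and checks. Each check asks that a polynomial of degree at most $2$ in the shares and the two final numbers vanish. Its coefficients depend only on the coins.

Use further coins to take a random linear combination $\Psi$ of these polynomials. Expanding it into monomials gives
$$\Psi=\sum_{i=1}^J\sigma_i\tau_i,\qquad J=O(d^4),$$
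where Alice knows every $\sigma_i$ and Bob knows every $\tau_i$. If $\Phi(a,b)=1$, truthful messages always give $\Psi=0$. If $\Phi(a,b)=0$, then $\Pr[\Psi=0]=O(d^2/p)$ for every strong prover.

*Stage 2: from an inner product to a point on a line.* We use the protocol of Aaronson and Wigderson [AW09]. For large $m$ we have $J<p$. The players interpolate polynomials $\sigma,\tau$ of degree less than $J$ with $\sigma(i)=\sigma_i$ and $\tau(i)=\tau_i$. The prover sends the coefficients of a polynomial $Q$ of degree at most $2J-2$. After fresh coins $\xi$ and $\zeta$, consider the equation
$$\sigma(\xi)\tau(\xi)=Q(\xi)+\zeta\sum_{i=1}^JQ(i).\tag{7}$$

If $\Psi=0$, sending $Q=\sigma\tau$ always satisfies (7). If $\Psi\ne0$, then $\sum_iQ(i)\ne0$ or $Q\ne\sigma\tau$. So (7) holds with probability at most $2J/p$.

The right side of (7) is linear in the messages. It therefore equals $\beta-\alpha$ for a number $\alpha$ known to Alice and a number $\beta$ known to Bob. Thus (7) says that Bob's point $(\tau(\xi),\beta)$ lies on Alice's line with slope $\sigma(\xi)$ and intercept $\alpha$.

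*Stage 3: from incidence to one bit.* Let $\Gamma$ be the bipartite incidence graph of the points and nonvertical lines of $\mathbb F_p^2$. It has $p^3$ edges. An incident point and line have distance $1$. Any other point and line have distance exactly $3$: join the point to a point of the line with a different first coordinate.

We use the classical description of graph distance through the cycle space. Fix a rooted spanning tree, and let $\pi(v)\in\mathbb F_2^{E(\Gamma)}$ indicate the path from the root to $v$. Fix a basis of the cycle space over $\mathbb F_2$. The prover sends one message over $\mathbb Z_2$ for each basis element. The two players' shares thus define elements $c_A$ and $c_B$ of the cycle space.

Let $v_A$ be Alice's line and $v_B$ be Bob's point. A final coin selects an edge $e$. Alice outputs $(\pi(v_A)+c_A)_e$, and Bob outputs $(\pi(v_B)+c_B)_e$.

The outputs disagree on the edge set
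$$\pi(v_A)+\pi(v_B)+c_A+c_B.$$
Its odd-degree vertices are exactly $v_A$ and $v_B$, so it contains a path between them. Conversely, even a weak prover controls $c_A+c_B$ and can make this set a shortest path. For both kinds of prover, the least probability of disagreement is therefore $\theta$ if (7) holds and $3\theta$ otherwise.

Part (a) follows from the construction. If $\Phi$ is unsatisfiable, (7) holds with probability $O(d^4/p)=o(1)$, which proves (c). Under the assumption of (b), some $s\in\mathbb Z_{2^m}$ has $\Phi(a,a+s)=1$ for a $1-o(1)$ fraction of all $a$. A weak prover who sends $s$ first and then plays as described achieves (b). ∎

### 6.3 Proof of Theorem 2.4

We solve the task in Theorem 3.4. Let $\Phi_0$ be the given formula. Adding a dummy variable if necessary, assume it has $v=2m$ variables.

Construct a $(1/v)$-biased multiset $S\subseteq\{0,1\}^v$ of polynomial size in polynomial time [NN93]. This means that every nontrivial character of $\mathbb F_2^v$ has average at most $1/v$ in absolute value on $S$. Put
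$$\Phi(t)=\bigvee_{s\in S}\Phi_0(t\oplus s).$$
If $\Phi_0$ is unsatisfiable, so is $\Phi$. In the other case, $\mathbb E_{s\in S}\Phi_0(t\oplus s)$ has mean at least $\mu$ over uniform $t$. By Parseval's identity, its variance is at most $v^{-2}$. Chebyshev's inequality shows that $\Phi$ accepts at least a $1-(\mu v)^{-2}$ fraction of its inputs.

Apply Lemma 6.3 to $\Phi$, and then Lemma 6.2 with $R=p^7$. The additive error is $O(p^{-4})=o(\theta)$. In $n\cdot m^{O(1)}$ time, we obtain two strings of length $n$, where
$$2^m\le n\le2^{m+(\log m)^{O(1)}}.$$
Both $\delta^-$ and $\delta^+$ are at least $(3-o(1))\theta$ in the unsatisfiable case. Both are at most $(1+o(1))\theta$ in the other case.

A $(3-\varepsilon)$-approximation of either version of edit distance distinguishes these cases for large $m$. The total time is at most
$$2^{\,2m+(\log m)^{O(1)}-m^\gamma}=2^v/v^{\omega(1)}.$$
Theorem 3.4 completes the proof. ∎
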